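\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{conj}{Conjecture}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\GK}{\mathrm{Gal}_K}
\newcommand{\pg}{(\varphi,\Gamma)}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
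\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}
\newcommand{\eps}{\epsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Xtri}{X^\square_{\mathrm{tri}}(\bar\rho)}
\newcommand{\Xpar}{X_{\mathrm{par}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}

\title[Non-regular trianguline and paraboline representations]
{Non-regular trianguline and paraboline representations for reductive groups}
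\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finite extension of $\Qp$ and let $G$ be a split connected reductive group.
We prove that every $G$-valued trianguline representation of the absolute Galois group of $K$,
with the parameter of any of its triangulations, is a point of the trianguline variety.
For $G=GL_n$ and $K=\Qp$ this is a conjecture of Fruttidoro.
We deduce the result from a theorem in which $G$ may be disconnected, for instance an $L$-group,
and the Borel subgroup is replaced by an arbitrary parabolic subgroup.
In the same generality we describe all the points of the variety with irreducible parameter.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The trianguline variety of Hellmann \cite{Hel} and Breuil, Hellmann and Schraen \cite{BHS17}
is the local counterpart of an eigenvariety. It is defined as a Zariski closure, and the set whose
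closure is taken contains only representations with regular parameters.
The definition therefore does not tell us whether the other trianguline representations belong to it.
We show that they all do. We also show that this fact is special neither to $GL_n$ nor to Borel subgroups.

Let $K$ and $L$ be finite extensions of $\Qp$, with $L$ large, and let $\GK$ be the absolute Galois
group of $K$. Let $G\supset B\supset T$ be a split connected reductive group over $\mathcal O_L$,
a Borel subgroup and a split maximal torus. A representation $\rho:\GK\to G(\mathcal O_L)$ is
\emph{trianguline} if its $\pg$-module over the Robba ring has a reduction to $B$.
The induced $T$-valued $\pg$-module is given by a character $\delta:K^\times\to T(L)$, the
\emph{parameter}. It is \emph{regular} if $H^0$ and $H^2$ of the rank one module $\cR(\alpha\circ\delta)$
vanish for every root $\alpha$. Let $\fX^\square_{\bar\rho}$ be the rigid space of framed deformations
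of the reduction $\bar\rho$ of $\rho$, and let $\mathcal T$ be the space of parameters.
The \emph{trianguline variety} $\Xtri$ is the Zariski closure in
$\fX^\square_{\bar\rho}\times\mathcal T$ of the trianguline pairs with regular parameter.
For general $G$ it was introduced by de Daruvar and studied by Conti, Moakher and Quast \cite{CMQ}.

\begin{conj}[Fruttidoro \cite{Fru}]
Let $K=\Qp$ and $G=GL_n$. If $\rho$ is trianguline of parameter $\delta$, then $(\rho,\delta)\in\Xtri$.
\end{conj}

The main theorems of \cite{Fru} establish this in three cases: when $n\le4$, when at most five of the
ratios $\delta_i/\delta_j$ with $i<j$ are non-regular, and when $H^2(\cR(\delta_i/\delta_j))=0$ for all $i<j$.
We prove it in all cases, for every field and every group.

\begin{thmx}\label{A}
Let $K$ be any finite extension of $\Qp$ and let $G$ be any split connected reductive group.
If $\rho:\GK\to G(\mathcal O_L)$ is trianguline of parameter $\delta$, then $(\rho,\delta)\in\Xtri$.
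\end{thmx}

In \cite{Fru} regularity is imposed only for the positive roots. By Theorem \ref{A} this gives the same closure.

Our main result is more general. Let $G$ be a reductive group, not necessarily connected, and let $P$
be the parabolic subgroup attached to a cocharacter, with Levi quotient $M$.
A $G$-valued $\pg$-module with a reduction to $P$ is called \emph{paraboline}, following \cite{Che},
and the induced $M$-valued $\pg$-module is its parameter. The role of the characters is now played by the
\emph{irreducible} parameters, those with no reduction to a proper parabolic subgroup of $M$.
Let $\cD$ be a versal family of $G$-valued $\pg$-modules over a rigid space $\fX$, for instance
$\fX^\square_{\bar\rho}$, and let $\cE$ be a versal family of parameters over a rigid space $Y$.
We let $\Xpar\subset\fX\times Y$ be the Zariski closure of the paraboline pairs with regular parameter.
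The precise definitions are in Section \ref{s2}.

\begin{thmx}\label{B}
Let $(x,y)\in\fX\times Y$ with $\cE_y$ irreducible. If $\cD_x$ is paraboline of parameter $\cE_y$,
then $(x,y)\in\Xpar$.
\end{thmx}

Besides Theorem \ref{A}, this covers trianguline representations valued in the $L$-group of a
non-split group. For $GL_n$ it applies to \emph{every} Galois representation, trianguline or not,
and to every maximal chain of saturated submodules of its $\pg$-module.

The proof also identifies the remaining points of $\Xpar$. For each embedding $\tau$ of $K$ we define in
\eqref{Ztau} an algebraic variety $\cZ_\tau$. For a Borel subgroup and regular integral weights it comes from one
of the components of $\widetilde\fg\times_\fg\widetilde\fg$ which appear in \cite{BHS19}.

\begin{thmx}\label{C}
Let $(x,y)\in\fX\times Y$ with $\cE_y$ irreducible. Then $(x,y)\in\Xpar$ if and only if, after inverting $t$,
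$\cD_x$ has a reduction to $P$ of parameter $\cE_y$ such that, for every $\tau$, the pair formed by
Fontaine's nilpotent operator and the Hodge filtration lies in $\cZ_\tau$.
\end{thmx}

See Theorem \ref{points} for the exact formulation. For the trianguline variety of $GL_n$,
descriptions of this kind were obtained at generic crystalline points in \cite{BHS19} and \cite{Wu24}.
Qian \cite{Qian} removed the crystalline hypothesis, under regularity assumptions which include distinct Sen weights.
For split $G$, the paper \cite{CMQ} shows that the points of $\Xtri$ are trianguline and gives a local model at
sufficiently regular points. We assume nothing about regularity or about the weights.
We do use that the parameter varies in a versal family. Our theorems thus make no claim about the varieties of
Breuil and Ding \cite{BD}, on which graded pieces of higher rank have to stay de Rham up to twist.

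As in \cite{Fru}, we begin by inverting $t$, which kills $H^2$, and we record the lost information as a lattice.
The argument of \cite{Fru} goes on to deform the given triangulation to a regular one.
We deform only the representation and the parameter, and we allow the nearby triangulations to have a different limit.
There are two main steps.

The first is a presentation of the Tannakian group of $\pg$-modules with $t$ inverted.
It turns our deformation problem into a single algebraic equation
\[
[\phi,N]+m_1=0,
\]
where $m_1$ is one graded component of a moment map. We obtain it by successive approximation, as in the
classification of Demushkin groups \cite{Lab}.

The second is a density theorem for the solutions of this equation. We prove it by induction on the relative
position of the parabolic subgroup and the Hodge filtration, using the correspondences attached to simple
reflections in \cite{BR}. The induction needs the weight map to be equidimensional once the parabolic subgroup has been
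forgotten. This follows by degenerating its zero fibre to a variety which is isotropic, for the same
reason as the nilpotent varieties of \cite{Lus} and \cite{Gin}.

\medskip
\noindent\textbf{Structure of the paper:}
Section \ref{section1} collects what we need about $\pg$-modules. In Section \ref{s2} we define $\Xpar$ and deduce
Theorem \ref{A} from Theorem \ref{B}. Section \ref{s3} reduces the problem to the construction of formal arcs.
The two steps above occupy Sections \ref{s4} and \ref{s5}, which are independent of each other.
Theorems \ref{B} and \ref{C} are proved in Section \ref{s6}.

\section{Preliminaries on \texorpdfstring{$\pg$}{(phi,Gamma)}-modules}\label{section1}

Let $k=\overline{\mathbb Q}_p$, let $\Sigma$ be the set of embeddings $K\to k$ and let $d=|\Sigma|$.
Points of rigid spaces are $k$-points. An \emph{Artin algebra} is a finite dimensional local $k$-algebra.
Objects and morphisms with coefficients in an Artin algebra are always understood to be defined
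over some finite extension of $L$.

Let $\cR_A$ be the Robba ring of $K$ with coefficients in $A$, and let $\cR=\cR_k$.
We write $z_\tau$ for $\tau\in\Sigma$ viewed as a character of $K^\times$.
The cyclotomic character is $\eps=|N_{K/\Qp}|\prod_\tau z_\tau$, and its Sen weights are $1$.
Up to a unit $t=\prod_\tau t_\tau$, with $t_\tau\cR\cong\cR(z_\tau)$.
By \cite[\S6.2]{KPX}, a $\pg$-module of rank one over an Artin algebra $A$ is $\cR_A(\eta)$ for a unique character $\eta$.
Moreover, for $D$ over $k$, a non-zero element of $H^0(D)$ is a monomial in the $t_\tau$ times a generator of a
saturated submodule. In particular $\cR(\eta)[1/t]$ is trivial exactly when $\eta=\prod_\tau z_\tau^{n_\tau}$ with $n_\tau\in\Z$.

Put $B_\tau=B_{\mathrm{dR}}\otimes_{K,\tau}k$. The tensor category of $\pg$-modules over an Artin algebra is equivalent
to that of $B$-pairs \cite{Ber,Nak13}. A $B$-pair is a $B_e$-representation $V$ of $\GK$, which we call its
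\emph{$B_e$-part}, together with a stable lattice $W_\tau^+$ in each of the $B_\tau$-representations $V_\tau$
obtained from $V$. Passing to the $B_e$-part corresponds to inverting $t$.
The $B_e$-representations with coefficients in $k$ form an abelian rigid tensor category, and each of them is the
$B_e$-part of a $B$-pair. We also write $\eps$ for the $B_e$-part of $\cR(\eps)$.

\subsection{Cohomology after inverting \texorpdfstring{$t$}{t}}

For a $B_e$-representation $V$ put $H^1(V)=\Ext^1(\mathbf 1,V)$. Define $H^1_g(V)$ and $C(V)$ by the exact sequence
\begin{equation}\label{loc}
0\to H^1_g(V)\to H^1(V)\to\bigoplus_\tau H^1(\GK,V_\tau)\to C(V)\to0 .
\end{equation}

\begin{lem}\label{coh}
\begin{enumerate}[(i)]
\item The functors $H^1$ and $C$ preserve surjections, and
$\dim H^1(V)=d\operatorname{rk}V+\dim\Hom(\mathbf 1,V)$.
\item We have $\dim C(V)=\dim\Hom(V,\eps)$.
\item For every $\tau$, the line $H^1(\GK,\eps_\tau)$ maps onto $C(\eps)$.
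\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be the $B_e$-part of $D$. We use the Euler characteristic formula and Tate duality \cite{Liu}.
We also use the long exact sequence \cite[\S2]{Nak14}
\[
H^i(D)\to H^i(D[1/t])\oplus\bigoplus_\tau H^i(\GK,W_\tau^+)\to\bigoplus_\tau H^i(\GK,V_\tau)\to H^{i+1}(D).
\]
Here $H^i(D[1/t])=\varinjlim_j H^i(t^{-j}D)$ equals $\Ext^i(\mathbf 1,V)$ for $i\le1$, and the terms
indexed by $\tau$ vanish for $i\ge2$.

Let $j$ be large. By the theorems of Tate and Sen, $t^jW_\tau^+$ has no cohomology, and $t^{-j}W_\tau^+$ has the same
cohomology as $V_\tau$. Hence $H^0(t^jD)=0$ and $H^i(t^{-j}D)=H^i(D[1/t])$.
The first equality, applied to $D^\vee(\eps)$, gives $H^2(t^{-j}D)=0$. So $H^2(D[1/t])=0$, and (i) follows.
The sequence for $t^jD$ identifies $C(V)$ with $H^2(t^jD)$, which is dual to
$H^0(t^{-j}D^\vee(\eps))=\Hom(V,\eps)$. This is (ii).

For (iii) take $D=\cR(\eps z_\tau^{-1})$. Then $H^2(D)=0$, and $H^1(\GK,W^+_{\tau'})=0$ for $\tau'\ne\tau$ because the
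weight at $\tau'$ is $1$. The sequence for $D$ gives the claim.
\end{proof}

\subsection{Lattices and filtrations}\label{filt}

Let $\Lambda_\tau\subset k$ be a finitely generated subgroup containing $\Z$.
Let $\widetilde S_\tau$ be the torus with character group $\Lambda_\tau$, and let
$S_\tau\subset\widetilde S_\tau$ be the subgroup with character group $\Lambda_\tau/\Z$.
Let $V=\bigoplus_{c\in\Lambda_\tau/\Z}V_c$ be a finite free module over an Artin algebra, with an action of $S_\tau$.
A \emph{$\tau$-filtration} of $V$ consists of a finite increasing filtration $(F_aV)_{a\in c}$ of each $V_c$
by direct summands, going from $0$ to $V_c$.

\begin{prop}\label{pdR}
There is a tensor equivalence $\omega_\tau$ from the $B_\tau$-representations with Sen weights in $\Lambda_\tau$ to the
representations of $S_\tau\times\Ga$. With coefficients in an Artin algebra, the stable free lattices $W^+\subset W$
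correspond to the $\Ga$-stable $\tau$-filtrations of $\omega_\tau(W)$, compatibly with morphisms and tensor products.
An invariant vector lies in $t^iW^+$ if and only if it lies in $F_{-i}$.
\end{prop}

For $\Lambda_\tau=\Z$, the functor $\omega_\tau$ is Fontaine's $D_{\mathrm{pdR}}$, and the statement is in
\cite[\S4]{Fon} and \cite[\S\S3.1--3.2]{BHS19}. The general case follows by decomposing $W$ and $W^+$ according to the
classes of the Sen weights modulo $\Z$ and twisting \cite[\S\S5.2--5.3]{Wu22}; this is also recalled in \cite[\S5]{Fru}.
To make the twists compatible with tensor products, choose rank one $B_\tau^+$-representations $\mathcal L_a$ of weight $a$
for $a$ in a basis of $\Lambda_\tau$, extend multiplicatively, and fix $\mathcal L_1\cong tB_\tau^+$.
Then $F_a=\bigl((W^+\otimes\mathcal L_{-a})[\log t]\bigr)^{\GK}$.

Let $\cG$ be a reductive group, possibly disconnected, with a homomorphism $S_\tau\to\cG$.
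Let $\cG_\tau$ be the identity component of its centralizer. A \emph{$\tau$-filtration for $\cG$} over $A$ is a
$\tau$-filtration of $V\otimes A$ for every representation $V$ of $\cG$, functorial and compatible with tensor products.
A homomorphism $h:\widetilde S_\tau\to\cG$ extending $S_\tau\to\cG$ \emph{splits} the filtration $F^h$, where $F^h_aV$ is the
sum of the weight spaces of weights $a,a-1,\dots$. The stabilizer of $F^h$ in $\cG_\tau$ is the parabolic subgroup $Q_h$
whose Lie algebra is the part of $\Lie\cG_\tau$ of weight $\le0$. Any two splittings of $F^h$ are conjugate under $Q_h$.

\begin{lem}\label{split}
Every $\tau$-filtration for $\cG$ over an Artin algebra $A$ is $gF^h$ for some $h$ over $k$ and some $g\in\cG_\tau(A)$.
Thus $\tau$-filtrations are the points of a disjoint union of flag varieties $\cG_\tau/Q_h$.
\end{lem}

\begin{proof}
Choose a homomorphism $\ell:\Lambda_\tau\to\Z$ with $\ell(1)>0$. The submodules $\sum_{\ell(a)\le n}F_a$ form an $S_\tau$-stable
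tensor filtration indexed by $n\in\Z$. By \cite[IV.2.2, IV.2.4]{Saa} it is split by a cocharacter, and its splittings form
a torsor under a unipotent group. The diagonalizable group $S_\tau$ therefore fixes a splitting.
Since $\Lambda_\tau$ embeds in $\Lambda_\tau/\Z\times\Z$, this splitting and the action of $S_\tau$ give a splitting $h_A$ of $F$ over $A$.
By rigidity of tori, $h_A=ghg^{-1}$ with $h$ defined over $k$ and $g$ congruent to $1$.
Such a $g$ centralizes $S_\tau$.
\end{proof}

\subsection{Sections in families}\label{sections}

Let $D$ be a $\pg$-module over an affinoid algebra $R$. Its cohomology is computed, compatibly with base change,
by a complex of finite projective modules in degrees $0,1,2$ \cite[\S4.4]{KPX}.
Let $\mathcal K_D$ be the cokernel of the transpose of the first differential, and put
$\HH(D)=\Spec\operatorname{Sym}\mathcal K_D$. Then $\HH(D)(A)=H^0(D_A)$ for every affinoid $R$-algebra $A$.

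The map $\HH(t_\tau D)\to\HH(D)$ is linear and injective on points, so it is a closed immersion by Nakayama's lemma.
The tensor product of sections is bilinear and functorial, so it comes from a map
$\mathcal K_{D\otimes D'}\to\mathcal K_D\otimes\mathcal K_{D'}$.
Polynomial operations on sections are therefore morphisms of $R$-schemes.

\section{Paraboline representations}\label{s2}

\subsection{Definitions}

For a linear algebraic group $\cG$, a \emph{$\cG$-module} is a faithful exact tensor functor $V\mapsto D(V)$ from the
representations of $\cG$ to $\pg$-modules. Equivalently, it is a $\cG$-torsor over the Robba ring with a Frobenius and a
commuting continuous action of $\Gamma$. A family of $\cG$-modules over a rigid space is \emph{versal} if the completion
of the space at each point is formally smooth over the groupoid of deformations of the fibre to Artin algebras.

For a cocharacter $\zeta$ of $\cG$, let $P_\cG(\zeta)$ be the group of all $g$ such that
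$\lim_{a\to0}\zeta(a)g\zeta(a)^{-1}$ exists. From now on $G$ is a reductive group over $L$, possibly disconnected,
and $\xi$ is a cocharacter of $G$. We put $P=P_G(\xi)=U\rtimes M$, where $M$ is the centralizer of $\xi$.
Let $Z$ be the identity component of the centre of $M$. The corresponding Lie algebras are $\fg,\fp,\fu,\fm,\fz$.

\begin{dfn}
Let $D$ be a $G$-module and $D_M$ an $M$-module, both over $k$.
\begin{enumerate}[(i)]
\item $D$ is \emph{paraboline of parameter $D_M$} if $D$ and $D_M$ are induced by the same $P$-module.
\item $D_M$ is \emph{irreducible} if it has no reduction to a subgroup $P_M(\zeta)\neq M$.
\item $D_M$ is \emph{regular} if $H^0(D_M(\fg/\fm))=H^2(D_M(\fg/\fm))=0$.
\end{enumerate}
\end{dfn}

Since $\fg/\fm$ is self-dual, regularity means that $D_M(\fg/\fm)$ and its twist by $\eps$ have no $H^0$.
By \S\ref{sections}, this is a Zariski open condition in families.

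\subsection{The paraboline variety}

Fix a versal family $\cD$ of $G$-modules over $\fX$ and a versal family $\cE$ of $M$-modules over $Y$.

\begin{dfn}
The \emph{paraboline variety} $\Xpar$ is the Zariski closure in $\fX\times Y$ of the set of all $(x,y)$ such that $\cE_y$ is
regular and $\cD_x$ is paraboline of parameter $\cE_y$.
\end{dfn}

The universal family over $\fX^\square_{\bar\rho}$ is versal. Indeed, the completion at $\rho$ is the space of framed
deformations of $\rho$ \cite[\S2.3]{Kis}, and an extension of \'etale $\pg$-modules is \'etale.

\begin{proof}[Proof of Theorem \ref{A}, assuming Theorem \ref{B}]
Take $P=B$, $M=T$, $\fX=\fX^\square_{\bar\rho}$ and $Y=\mathcal T$. The family over $\mathcal T$ is versal by the classification
in rank one, and every $T$-module is irreducible. With these choices $\Xpar=\Xtri$.
\end{proof}

For other $M$, we obtain a versal family by twisting the universal framed deformation of an $M$-valued residual
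representation by the unramified characters $K^\times\to Z$.
If $M=\prod_i GL_{n_i}$, a parameter $(D_i)_i$ is irreducible when no $D_i$ has a proper non-zero saturated submodule.
If $G$ is an $L$-group with finite Galois part, we may take for $\xi$ the sum of the positive coroots, so that $P={}^LB$ and $M={}^LT$.
The parameters of $L$-homomorphisms are then irreducible, because $\GK$ surjects onto $\pi_0(M)$.

\section{Strategy}\label{s3}

We describe reductions to $P$ by sections of a $\pg$-module, as in Drinfeld's compactification \cite{BG}.
Embed $P$ in $G\times M$ by the inclusion and the projection. The quotient $(G\times M)/P=G/U$ is quasi-affine.
It is therefore the orbit $O$ of a vector $v_0$, with stabilizer $P$, in a representation $\VV$ of $G\times M$.
Choose equivariant polynomial maps $f_i:\VV\to\VV_i$, for $i=1,2$, such that
\[
O=\{v\in\VV: f_1(v)=0,\ f_2(v)\ne0\}
\]
as schemes. To find them, take stable finite dimensional spaces of generators for the ideals of $\overline O$ and $\overline O\setminus O$.

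Let $\operatorname{Sp}R$ be an affinoid neighbourhood of $(x,y)\in\fX\times Y$, and let $\mathbb D$ be the $G\times M$-module
over $R$ given by $\cD$ and $\cE$. Let $\Red\subset\HH(\mathbb D(\VV))$ be the locally closed subscheme defined by
\[
f_1(v)=0,\qquad f_2(v)\notin\HH(t_\tau\mathbb D(\VV_2))\ \text{ for all }\tau .
\]
Over $k$, a section which is divisible by no $t_\tau$ generates a saturated submodule, so it vanishes nowhere.
Hence the $k$-points of $\Red$ are the invariant sections of the bundle with fibre $O$. These are the reductions to $P$
of the fibres of $\mathbb D$. Let $\Red^\reg$ be the open subscheme where the parameter is regular.

An \emph{arc} at $(x,y)$ is a homomorphism of $L$-algebras $R\to k[[s]]$ which reduces to $(x,y)$ modulo $s$.

\begin{thm}\label{strategy}
We have $(x,y)\in\Xpar$ if and only if there is an arc at $(x,y)$ whose generic point lifts to $\Red^\reg(k((s)))$.
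\end{thm}

\begin{proof}
The scheme $\Red^\reg$ is of finite type over the Jacobson ring $R$. Thus its $k$-points are dense, and its image in
$\Spec R$ is constructible. Closures of constructible sets commute with flat base change.
So the closures of these images glue as $R$ varies, and they give $\Xpar$.

An arc as in the statement shows that $(x,y)$ is in this closure.
Conversely, suppose that $(x,y)$ is in the closure. If it is in the image, take a constant arc.
Otherwise it lies on an integral curve in $\Spec R$ whose generic point is in the image.
That generic point lifts to $\Red^\reg$ over a finite extension of its residue field.
We normalize the curve in this extension and complete at a point above $(x,y)$.
\end{proof}

\section{The Tannakian group of \texorpdfstring{$B_e$}{Be}-representations}\label{s4}

\subsection{A presentation}

Fix finitely many simple $B_e$-representations, among them $\eps$. Let $\cC^{\mathrm{ss}}$ be the category generated by them
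under sums, tensor products, duals and subquotients. Let $\cC$ be the category of successive extensions of objects of
$\cC^{\mathrm{ss}}$. Let $\Lambda_\tau$ be the group generated by their Sen weights at $\tau$. It is finitely generated, and
each $V\mapsto\omega_\tau(V_\tau)$ is a fibre functor on $\cC$.

Let $\Pi$ be the Tannakian group of one of these fibre functors. As the characteristic is $0$, the category $\cC^{\mathrm{ss}}$ is
semisimple. Therefore $\Pi=\Pi_u\rtimes S$, where $\Pi_u$ is pro-unipotent and $S$, the group of $\cC^{\mathrm{ss}}$, is a reductive
algebraic group. Let $\ff=\Lie\Pi_u$, and let $\ff=\ff^{(1)}\supset\ff^{(2)}\supset\cdots$ be its closed lower central series.
Linear maps and tensor products involving pro-finite dimensional spaces are taken to be continuous and completed.
For an $S$-module $V$ we write $V_\eps$ for the $\eps$-isotypic part and $v\mapsto v_\eps$ for the projection onto it.

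The groups $H^1(V)$ are finite dimensional, so $\Pi$ is a countable limit of algebraic groups.
As $k$ is algebraically closed, all our fibre functors are isomorphic. A choice of isomorphisms gives homomorphisms
$S_\tau\times\Ga\to\Pi$. After conjugation, $S_\tau$ maps into $S$. The factor $\Ga$ is then given by an element
\[
\nu_\tau\in\ff^{S_\tau},
\]
which is Fontaine's operator. We remain free to rescale $\nu_\tau$ and to conjugate it by $\Pi_u^{S_\tau}$.

For $V$ semisimple we have $H^1(V)=\Hom_S(\ff/\ff^{(2)},V)$ and $H^1(\GK,V_\tau)=V^{S_\tau}$.
The middle map of \eqref{loc} is evaluation at the $\nu_\tau$.
Let $\Xi$ be the quotient of $\ff/\ff^{(2)}$ by the closed $S$-submodule generated by the $\nu_\tau$, so that
$\Hom_S(\Xi,V)=H^1_g(V)$.

A skew tensor $q\in(\Xi\otimes\Xi)_\eps$ pairs $H^1_g(V)$ with $H^1_g(V^\vee(\eps))$. We call $q$ \emph{non-degenerate} if these
pairings are perfect for all simple $V$. For maps $\theta,\theta'$ from $\Xi$ to a Lie algebra, we write $[\theta,\theta'](q)$
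for the image of $(\theta\otimes\theta')(q)$ under the bracket. It is symmetric in $\theta$ and $\theta'$.

\begin{thm}\label{presentation}
We can choose the $\nu_\tau$, an $S$-equivariant section $\theta:\Xi\to\ff$ and a non-degenerate $q$ with the following property.
For every finite dimensional nilpotent Lie algebra $\fk$ with an action of $S$, evaluation at $\theta$ and the $\nu_\tau$ identifies
the $S$-equivariant homomorphisms $\ff\to\fk$ with the solutions in $\Hom_S(\Xi,\fk)\times\prod_\tau\fk^{S_\tau}$ of
\begin{equation}\label{rel}
[\theta,\theta](q)+\sum_\tau(\nu_\tau)_\eps=0 .
\end{equation}
\end{thm}

\begin{proof}
\emph{Step 1: free generators.}
By Lemma \ref{coh}(i), the functor $\Ext^2_\cC(\mathbf 1,-)$ vanishes. Thus $H^2(\ff,k)=0$, and $\ff$ is the free pro-nilpotent
Lie algebra on any lift of $\ff/\ff^{(2)}$ (see for instance \cite{HM}).

Choose any equivariant section $\theta$. For $V$ simple, consider the injection
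\[
H^1(V)\to\Hom_S(\Xi,V)\oplus\bigoplus_\tau V^{S_\tau}.
\]
By Lemma \ref{coh}(ii) and (iii), it is bijective if $V\ne\eps$. For $V=\eps$ its image is a hyperplane
$\sum_\tau c_\tau\nu_\tau=0$ with all $c_\tau\ne0$. Rescale the $\nu_\tau$ so that $c_\tau=1$, and fix $\tau_0\in\Sigma$.
Then $\sum_\tau(\nu_\tau)_\eps\in\ff^{(2)}$. Moreover, an equivariant homomorphism $\ff\to\fk$ amounts to a free choice of the
images of $\theta$ and of the $\nu_\tau$, with the single component $(\nu_{\tau_0})_\eps$ left out.
This stays true if we change $\theta$ and the $\nu_\tau$ by elements of $\ff^{(2)}$.
It is therefore enough to arrange that \eqref{rel} holds in $\ff$.

\emph{Step 2: the quadratic term.}
The Lie algebra $\ff$ is topologically generated by $\theta(\Xi)$ and the $g\nu_\tau$ with $g\in S$.
We have $[b,g\nu_\tau]_\eps=\eps(g)[g^{-1}b,\nu_\tau]_\eps$. Since $\eps$ is trivial on $S_\tau$, the element $[b,\nu_\tau]_\eps$
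depends only on the projection of $b$ to the $S_\tau$-invariants. Hence
\begin{equation}\label{span}
\ff^{(j+1)}_\eps=[\theta(\Xi),\ff^{(j)}]_\eps+\sum_\tau\bigl[(\ff^{(j)})^{S_\tau},\nu_\tau\bigr]_\eps .
\end{equation}
In the same way, there are a skew tensor $q\in(\Xi\otimes\Xi)_\eps$ and elements $b_\tau\in\ff^{S_\tau}$ with
\[
[\theta,\theta](q)+\sum_\tau\bigl(\nu_\tau+[b_\tau,\nu_\tau]\bigr)_\eps\in\ff^{(3)} .
\]
We replace $\nu_\tau$ by $\exp(\ad b_\tau)\nu_\tau$. Then \eqref{rel} holds modulo $\ff^{(3)}$.

\emph{Step 3: $q$ is non-degenerate.}
Let $V$ be simple and let $0\ne a\in H^1_g(V)$. The class $a$ defines a non-split extension
\[
0\to\eps\to V'\to V^\vee(\eps)\to0
\]
on which all the $\nu_\tau$ act by zero. We have $\Hom(V',\eps)=\Hom(V^\vee(\eps),\eps)$.
By Lemma \ref{coh}, the surjection $C(V')\to C(V^\vee(\eps))$ is bijective, so $C(\eps)\to C(V')$ is zero.
Consequently there is an extension $V''$ of $\mathbf 1$ by $V'$ on which $\nu_\tau$ acts by zero for $\tau\ne\tau_0$,
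while $\nu_{\tau_0}$ acts through a non-zero map $\mathbf 1\to\eps$.
The class $a'$ of $V''/\eps$ lies in $H^1_g(V^\vee(\eps))$.

The ideal $\ff^{(3)}$ kills $V''$. By Step 2, $[\theta,\theta](q)$ acts on $V''$ by a non-zero map.
Up to sign, this map is twice the pairing of $a$ and $a'$. So the pairing has no left kernel.
Exchanging $V$ and $V^\vee(\eps)$ shows that it is perfect.

\emph{Step 4: higher terms.}
Suppose that the left side of \eqref{rel} lies in $\ff^{(j+1)}$, with $j\ge2$.
By non-degeneracy, every element of $(\Xi\otimes\ff^{(j)})_\eps$ is $(1\otimes\theta')(q)$ for some $\theta'\in\Hom_S(\Xi,\ff^{(j)})$.
By \eqref{span}, the left side of \eqref{rel} therefore equals
\[
-2[\theta,\theta'](q)-\sum_\tau[b_\tau,\nu_\tau]_\eps
\]
for some such $\theta'$ and some $b_\tau\in(\ff^{(j)})^{S_\tau}$.
Replace $\theta$ by $\theta+\theta'$ and $\nu_\tau$ by $\exp(\ad b_\tau)\nu_\tau$.
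Now \eqref{rel} holds modulo $\ff^{(2j)}\subset\ff^{(j+2)}$. These modifications converge, and \eqref{rel} holds in the limit.
\end{proof}

\subsection{Removing the cyclotomic twist}

We now compare the quadratic term of \eqref{rel} with one given by an invariant tensor. Let $S'=\ker(\eps:S\to\Gm)$.
As $\eps$ has infinite order and $S$ is reductive, there is an $S$-invariant element $\mu\in\Lie S$ with $d\eps(\mu)=1$.
In particular $S$ is generated by $S'$ and a central torus. The simple $S'$-modules are thus the restrictions of the simple
$S$-modules. The extensions to $S$ of such a restriction $V|_{S'}$ are the $V(\eps^j)$ with $j\in\Z$, and these are pairwise distinct.

\begin{prop}\label{untwist}
There are an $S'$-module $\overline\Xi$ with finite multiplicities, a non-degenerate invariant skew tensor
$\bar q\in\overline\Xi\otimes\overline\Xi$, and an isomorphism
\[
\Hom_S(\Xi,\fk)\cong\fk^S\oplus\fk_\eps\oplus\Hom_{S'}(\overline\Xi,\fk),\qquad\theta\mapsto(\phi,N,e),
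\]
functorial in the finite dimensional $S$-module $\fk$, such that, when $\fk$ is a Lie algebra,
\[
[\theta,\theta](q)=[\phi,N]+[e,e](\bar q)_\eps .
\]
\end{prop}

\begin{proof}
For $V$ simple, let $n(V)=\sum_\tau\dim V/V^{S_\tau}$ be the number of its non-integral Sen weights.
By Lemma \ref{coh}, the multiplicity of $V$ in $\Xi$ is $1$ if $V=\mathbf 1$ or $V=\eps$, and it is $n(V)$ otherwise.
With suitable basis vectors, the two exceptional lines give $\phi$, $N$ and the term $[\phi,N]$.

We have $n(V)=n(V(\eps))=n(V^\vee)$. We claim that $n(V)$ is even if $V|_{S'}$ is self-dual.
In that case the weights modulo $\Z$ at each $\tau$ are symmetric under negation, so $n(V)$ has the parity of the number of
weights in $\frac12+\Z$. If $\det V$ is the $B_e$-part of $\cR(\eta)$, this is the parity of $\sum_\tau2\wt_\tau(\eta)$.
Now $\eta^2=\eps^j\prod_\tau z_\tau^{n_\tau}$ for some integers $j$ and $n_\tau$, and $2\wt_\tau(\eta)=j+n_\tau$.
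Evaluating at $-1\in K^\times$ shows that $\sum_\tau(j+n_\tau)$ is even. This proves the claim.

Let $\overline\Xi$ be the product in which each simple $S'$-module $V|_{S'}$ occurs $n(V)$ times.
By the above it has a non-degenerate invariant skew tensor $\bar q$.
For $V$ not a power of $\eps$, the isotypic parts $\Xi_V$ and $\overline\Xi_V$ are isomorphic $S'$-modules.
Choose the isomorphisms so that they carry the component of $q$ in $\Xi_V\otimes\Xi_{V^\vee(\eps)}$ to the component of $\bar q$ in
$\overline\Xi_V\otimes\overline\Xi_{V^\vee}$. This can be done separately for each pair $\{V,V^\vee(\eps)\}$.
If the two members coincide, we use that symplectic $S'$-modules over $k$ which are isomorphic as modules are isometric.

These isomorphisms identify $\bigoplus_j\Hom_S(\Xi_{V(\eps^j)},\fk)$ with $\Hom_{S'}(\overline\Xi_V,\fk)$, which defines $e$.
The contribution of the components of types $V$ and $V^\vee(\eps^j)$ to $[e,e](\bar q)$ is of type $\eps^j$.
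The terms with $j=1$ are exactly the remaining terms of $[\theta,\theta](q)$.
\end{proof}

\subsection{From \texorpdfstring{$\pg$}{(phi,Gamma)}-modules to linear algebra}\label{dict}

Let $A$ be an Artin algebra. The fibre functor is exact and faithful, so it preserves and detects flatness over $A$.
Let $\cG$ be reductive. By Proposition \ref{pdR}, a $\cG$-module over $A$ with $B_e$-parts in $\cC$ is the same as
a pair $(r,F)$ up to conjugation, where
\begin{itemize}
\item $r:\Pi_A\to\cG_A$ is a homomorphism;
\item $F=(F_\tau)_\tau$, and $F_\tau$ is a $\tau$-filtration for $\cG$ which is stable under $dr(\nu_\tau)$.
\end{itemize}
As $S$ is reductive, we can and do take $r|_S$ to be defined over $k$. This can be done compatibly along surjections of Artin algebras.
Since $\cC$ is closed under extensions, this description applies to all deformations of a $\cG$-module to which it applies.

Suppose that it applies to the fibre of $\mathbb D$ at $(x,y)$. An arc then gives a pair $(r,F)$ for $G\times M$ over $k[[s]]$,
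that is, a compatible system of pairs modulo the powers of $s$.
For every $V$, the module $\HH(\mathbb D(V))(k[[s]])$ consists of the $\Pi$-invariant vectors in $V\otimes k[[s]]$ which lie in
all the $F_{\tau,0}$. We obtain the $k((s))$-points by inverting $s$. Hence the lifts of the generic point of the arc to $\Red$ form the set
\begin{equation}\label{redpoints}
\bigl\{v\in O(k((s)))^\Pi:\ v\in F_{\tau,0}\VV\text{ and }f_2(v)\notin F_{\tau,-1}\VV_2\text{ for all }\tau\bigr\}.
\end{equation}
The same formula over $k$ describes the points of $\Red$ above $(x,y)$.

\section{Density of the regular locus}\label{s5}

\subsection{The algebraic model}\label{model}

In this section all varieties are reduced and defined over $k$. We fix the following data.
\begin{itemize}
\item A connected reductive group $\mathbf G$ with a Borel subgroup $\mathbf B$. Their Lie algebras are
$\mathbf g\supset\mathbf b=\mathbf t\oplus\mathbf n$, and $\mathcal B=\mathbf G/\mathbf B$ is the variety of Borel subgroups.
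\item A connected reductive subgroup $H\subset\mathbf G$ with a Borel subgroup $B_H\subset\mathbf B$.
Their Lie algebras are $\fh\supset\fb_H$, and $\fn_H=\Lie R_u(B_H)$.
\item A semisimple element $\mu\in\fb_H$ whose eigenspaces give a grading $\fh=\bigoplus_{j\in\Z}\fh_j$.
We put $\fb_j=\fb_H\cap\fh_j$, and $H_0\supset B_0$ are the connected groups with Lie algebras $\fh_0\supset\fb_0$.
\item A symplectic representation $E$ of $H$ with a $B_H$-stable Lagrangian subspace $E_+$.
\end{itemize}
We identify $\mathbf g$ and $\fh$ with their duals by invariant symmetric forms.
Let $m_E:E\to\fh$ be the quadratic moment map, and let $\pr:\mathbf g\to\fh$ be the transpose of the inclusion. Then
\[
m_E(E_+)\subset\fn_H,\qquad\pr(\mathbf n)=\fn_H,\qquad\pr(\mathbf b)=\fb_H .
\]
Write $m=m_E(e)+\pr(\nu)$, and let $m_j$ be its component in $\fh_j$. Define
\[
\cA=\{(\phi,N,e,\nu)\in\fb_0\times\fb_1\times E_+\times\mathbf b:\ [\phi,N]+m_1=0\}.
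\]
Since $\mathbf n$ surjects onto $\fb_1$, this is an affine space of dimension $\dim\fb_0+\dim E_++\dim\mathbf b$.

Let $\widetilde{\mathbf g}=\{(\nu,B')\in\mathbf g\times\mathcal B:\nu\in\Lie B'\}$. Let $\kappa:\widetilde{\mathbf g}\to\mathbf t$ be the
weight map, which sends $(\nu,g\mathbf B)$ to $\Ad(g^{-1})\nu$ modulo $\mathbf n$.
For $w$ in the Weyl group of $\mathbf G$, put
\[
V_w=\{(\nu,B')\in\widetilde{\mathbf g}:\ \nu\in\mathbf b,\ B'\in\mathbf Bw\mathbf B/\mathbf B\},
\qquad \cM_w=\cA\times_{\mathbf b}\overline{V_w}.
\]
The variety $V_w$ is a vector bundle over a Schubert cell, of total dimension $\dim\mathbf b$.
We view $\cM_w$ as a closed $B_0$-stable subvariety of
\[
\mathcal X=\fh_0\times\fh_1\times E\times\widetilde{\mathbf g}.
\]
The group $H_0$ acts on $\mathcal X$. We let $\Gm$ act with weight $1$ on $\phi,N,e$ and with weight $2$ on $\nu$.

Let $\cM_w^\circ\subset\cM_w$ be the open subset where $(\nu,B')\in V_w$ and $\ad\phi$ is invertible on $\fh_1$.
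On it the equation determines $N$, and $\phi=\mu$ is allowed. So $\cM_w^\circ$ is irreducible of dimension $\dim\cA$. Put
\[
I_w=H_0\cdot\overline{\cM_w^\circ}\subset\mathcal X .
\]
This set is irreducible and $\Gm$-stable, and it is closed because $H_0/B_0$ is complete.
A general $\phi$ lies in finitely many Borel subalgebras of $\fh_0$, so
\begin{equation}\label{dimI}
\dim I_w=\dim\cA+\dim H_0/B_0=\dim\fh_0+\tfrac12\dim E+\dim\mathbf b .
\end{equation}
We do not claim that $\cM_w^\circ$ is dense in $\cM_w$. The goal of this section is to prove that it is dense up to conjugation.

\begin{thm}\label{density}
For every $w$ we have $\cM_w\subset I_w$.
\end{thm}

\subsection{The fibres of the weight map}

We use the following remark twice. Let $\Gm$ act on a variety so that all limits at $0$ exist, and let $\pi$ be an
equivariant map to a vector space with positive weights. Then no fibre of $\pi$ has larger dimension than $\pi^{-1}(0)$.
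Indeed, the set of points where the local fibre dimension is at least a given number is closed and $\Gm$-stable.

\begin{prop}\label{equidim}
Every fibre of $\kappa:I_w\to\mathbf t$ has dimension at most $\dim I_w-\dim\mathbf t$.
\end{prop}

\begin{proof}
Let $I^0$ be the fibre over $0$. By the remark and \eqref{dimI}, it is enough to show that
\begin{equation}\label{goal}
\dim I^0\le\dim\fh_0+\tfrac12\dim E+\dim\mathbf n .
\end{equation}
Consider the symplectic variety $\mathbb M=\fh\times\fh\times E\times T^*\mathcal B$, where $T^*\mathcal B=\kappa^{-1}(0)\subset\widetilde{\mathbf g}$.
We choose the signs of the symplectic forms so that the moment map for $H$ is $[\phi,N]+m$. The closed $B_H$-stable subset
\[
\mathbb L=\fb_H\times\fn_H\times E_+\times\{(\nu,B')\in T^*\mathcal B:\nu\in\mathbf n\}
\]
is a finite union of smooth Lagrangian subvarieties, as its last factor is the union of the conormal bundles of the Schubert cells.
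For $c\in k$ put
\[
\cN_c=H\cdot\{p\in\mathbb L:\ [\phi,N]-cN+m=0\}\subset\mathbb M .
\]

We first bound $\dim\cN_0$. Let $\Theta$ be a smooth isotropic subvariety on which the moment map vanishes, and let $p\in\Theta$.
The moment map vanishes on $H\cdot\Theta$, so $\fh\cdot p$ is orthogonal to itself and to $T_p\Theta$.
Thus the differential of $H\times\Theta\to\mathbb M$ has isotropic image everywhere, and $\dim H\cdot\Theta\le\frac12\dim\mathbb M$.
Finitely many such sets $H\cdot\Theta$ cover $\cN_0$.

The $\cN_c$ are the fibres of a subset of $\mathbb A^1\times\mathbb M$, which is closed because $H/B_H$ is complete.
It is $\Gm$-stable if we give $c$ the weight $1$. By the remark,
\begin{equation}\label{N1}
\dim\cN_1\le\dim\cN_0\le\dim\fh+\tfrac12\dim E+\dim\mathbf n .
\end{equation}

Let $\Omega$ be the set of $\phi\in\fh_0$ such that $\ad\phi+j$ is invertible on $\fh_j\oplus\fh_{j+1}$ for all $j\ne0$.
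It is an $H_0$-stable open neighbourhood of $0$. The components of $I^0$ are $\Gm$-stable, so the subset $I^0_\Omega$
where $\phi\in\Omega$ is dense in $I^0$. For a point of $I^0_\Omega$ put
\[
\widetilde N=N-\sum_{j\ne1}(\ad\phi+j-1)^{-1}m_j .
\]
Then $[\mu+\phi,\widetilde N]-\widetilde N+m=0$. If the point lies in $\cM_w$, then $\nu$ is a nilpotent element of $\mathbf b$,
so $m$ and $\widetilde N$ lie in $\fn_H$. The construction is $H_0$-equivariant, and we obtain a map
\[
H\times^{H_0}I^0_\Omega\to\cN_1,\qquad(g,\phi,N,e,\nu,B')\mapsto g\cdot(\mu+\phi,\widetilde N,e,\nu,B').
\]
It has finite fibres, because $(g,\phi)\mapsto\Ad(g)(\mu+\phi)$ is an \'etale map $H\times^{H_0}\Omega\to\fh$.
Now \eqref{N1} gives \eqref{goal}.
\end{proof}

\subsection{Induction on the relative position}

Let $\alpha$ be a simple root, with reflection $s_\alpha$ and minimal parabolic subgroup $\mathbf P_\alpha$.
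Through each point $B'=g\mathbf B$ of $\mathcal B$ passes the line $g\mathbf P_\alpha/\mathbf B$.
These lines form a $\mathbb P^1$-bundle over $\widetilde{\mathbf g}$, with a section given by $B'$.
The element $\nu$ induces a vector field $\nu^\alpha$ on the line, and $\nu^\alpha$ vanishes at $B'$.
Dividing by the equation of this section, we get a section of a line bundle which has degree $1$ on the fibres.
Let $C_\alpha$ be its zero locus.

The points of $C_\alpha$ are triples $(\nu,B',B'')$ with $\nu\in\Lie B'\cap\Lie B''$.
The projection $C_\alpha\to\widetilde{\mathbf g}$ to $(\nu,B')$ is an isomorphism where $\nu^\alpha\ne0$, and there $B''$ is the second zero of $\nu^\alpha$.
Where $\nu^\alpha=0$, its fibre is the whole line.

\begin{lem}\label{codim}
If $ws_\alpha>w$, the locus $\Delta=\{\nu^\alpha=0\}$ has codimension at least $2$ in $I_w$.
\end{lem}

\begin{proof}
On $\Delta$ we have $\alpha(\kappa)=0$. By Proposition \ref{equidim}, the locus where a root other than $\pm\alpha$ also vanishes on
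$\kappa$ has codimension at least $2$. The rest of $\Delta$ is contained in $H_0\cdot\Delta'$, where $\Delta'\subset\cM_w$ is the
$B_0$-stable locus on which $\nu^\alpha=0$ and only $\pm\alpha$ vanish on $\kappa$.
By \eqref{dimI} it is enough to prove that $\dim\Delta'\le\dim\cA-2$.

We first show that $\Delta'\to\cA$ has finite fibres. The congruence $\nu\equiv w\kappa$ modulo $\mathbf n$ holds on $V_w$, hence on $\overline{V_w}$.
So $\nu$ determines $\kappa$. To count the possible $B'$, we may conjugate $\nu$ by $\mathbf B$ and assume that its semisimple part is $w\kappa$.
The condition $\kappa(\nu,B')=\kappa$ then forces $B'$ to lie in the orbit of $w\mathbf B$ under the centralizer of $w\kappa$.
This centralizer is connected with roots $\pm w\alpha$, so the orbit is the line $w\mathbf P_\alpha/\mathbf B$.
The line contains $ws_\alpha\mathbf B$, which is not in $\overline{\mathbf Bw\mathbf B}/\mathbf B$.
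It therefore meets this Schubert variety in finitely many points.

The image of $\Delta'$ lies in the hypersurface of $\cA$ where $w\alpha$ vanishes on $\nu$ modulo $\mathbf n$.
This hypersurface is again an affine space. It contains points where $\nu$ is a regular element of $\mathbf g$:
take $\nu$ regular nilpotent, $\phi=\mu$, $e=0$ and $N=-m_1$.
On $\Delta'$ the element $\nu$ is not regular, since it lies in infinitely many Borel subalgebras.
So the image of $\Delta'$ has codimension at least $2$ in $\cA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
We argue by induction on the length. The variety $\cM_1=\cA$ is irreducible, so the statement holds for $w=1$.
Assume it for $w$, and let $ws_\alpha>w$. Put $J=I_w\times_{\widetilde{\mathbf g}}C_\alpha$, and let $\psi:J\to\mathcal X$ be the
$H_0$-equivariant map which replaces $B'$ by $B''$.

Locally, $J$ is cut out by one equation in a $\mathbb P^1$-bundle over $I_w$. Hence all its components have dimension at least $\dim I_w$.
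By Lemma \ref{codim}, the part of $J$ above $\Delta$ has smaller dimension, and the rest is isomorphic to $I_w\setminus\Delta$.
Therefore $J$ is irreducible. Above a point of $\cM_w^\circ$ with $\alpha(\kappa)\ne0$ we have $B''\ne B'$.
Then $B''\in\mathbf Bws_\alpha\mathbf B/\mathbf B$, and the image under $\psi$ lies in $\cM^\circ_{ws_\alpha}$.
The $H_0$-translates of such points are dense in $J$, so
\[
\psi(J)\subset I_{ws_\alpha}.
\]

Next, for every $(\nu,B'')\in\overline{V_{ws_\alpha}}$ there is a $B'$ with $(\nu,B')\in\overline{V_w}$ and $(\nu,B',B'')\in C_\alpha$.
This condition is closed because $\mathcal B$ is complete, so we only need to check it on $V_{ws_\alpha}$.
If $B''=bws_\alpha\mathbf B$ with $b\in\mathbf B$, we can take $B'=bw\mathbf B$, since
$\mathbf b\cap\Ad(ws_\alpha)\mathbf b\subset\Ad(w)\mathbf b$.

Given a point of $\cM_{ws_\alpha}$, replace its flag $B''$ by such a $B'$. The result lies in $\cM_w$, hence in $I_w$ by induction.
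Thus the given point lies in $\psi(J)\subset I_{ws_\alpha}$.
\end{proof}

\section{Proof of Theorems \ref{B} and \ref{C}}\label{s6}

\subsection{The parameter}

Fix $(x,y)\in\fX\times Y$ with $\cE_y$ irreducible. Choose $\cC$ so that it contains the $B_e$-parts of $\cD_x$ and $\cE_y$.
By \S\ref{dict} and Lemma \ref{split}, the parameter $\cE_y$ is given by a homomorphism $\sigma:\Pi\to M$ and by filtrations
split by homomorphisms $h_\tau:\widetilde S_\tau\to M$.

\begin{lem}\label{irred}
Every closed subgroup of $M$ containing $\sigma(\Pi)$ is reductive. In particular $\sigma$ factors through $S$.
The identity component of the centralizer of $\sigma$ in $M$ is $Z$.
\end{lem}

\begin{proof}
The variety $M/P_M(\zeta)$ is complete, so a reduction of the $B_e$-part to $P_M(\zeta)$ extends to the lattices.
Hence $\sigma(\Pi)$ lies in no proper subgroup $P_M(\zeta)$. By the theorem of Borel and Tits, a subgroup with non-trivial
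unipotent radical lies in such a subgroup (see \cite[\S6]{BMR} for disconnected groups). This gives the first assertions.
The centralizer of $\sigma$ is then reductive. Each of its cocharacters $\zeta$ satisfies $P_M(\zeta)=M$, so it is central in $M$.
\end{proof}

We let $S$ act on $G$ through $\sigma$. Let $G_\tau$ be the identity component of the centralizer of $S_\tau$ in $G$.
Let $P_\tau$, $M_\tau$ and $U_\tau$ be its intersections with $P$, $M$ and $U$, and let $\fp_\tau=\Lie P_\tau$.
We write $F_M^{h_\tau}$ and $F^{h_\tau}$ for the filtrations for $M$ and $G$ split by $h_\tau$, and $Q_\tau\subset G_\tau$ for the stabilizer of $F^{h_\tau}$.
Define
\begin{equation}\label{Ztau}
\cV_\tau=\{(\nu,F)\in\fp_\tau\times U_\tau F^{h_\tau}:\ \nu\text{ preserves }F\},\qquad
\cZ_\tau=\overline{\cV_\tau}\subset\fp_\tau\times G_\tau/Q_\tau .
\end{equation}
The following is the exact form of Theorem \ref{C}.

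\begin{thm}\label{points}
We have $(x,y)\in\Xpar$ if and only if $\cD_x$ is given by a pair $(r,F)$ such that
$r(\Pi)\subset P$, $r|_S=\sigma$ and $(dr(\nu_\tau),F_\tau)\in\cZ_\tau$ for every $\tau$.
\end{thm}

We first identify the conditions on filtrations in \eqref{redpoints}. We will use a standard fact, which one checks on tangent spaces:
the connected components of the fixed locus in $O$ of a reductive subgroup of $G\times M$ are orbits of its connected centralizer.

\begin{lem}\label{cell}
Let $F$ be a $\tau$-filtration for $G$ over an algebraically closed field containing $k$.
Filter the representations of $G\times M$ by $(F,F_M^{h_\tau})$.
Then $F\in U_\tau F^{h_\tau}$ if and only if $v_0\in F_0\VV$ and $f_2(v_0)\notin F_{-1}\VV_2$.
\end{lem}

\begin{proof}
If $F=uF^{h_\tau}$, the splitting $(uh_\tau u^{-1},h_\tau)$ takes values in $P$. So $v_0$ and the non-zero vector $f_2(v_0)$ have weight $0$.

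Conversely, let $h$ be a splitting of $(F,F_M^{h_\tau})$, and let $v_0'$ be the component of $v_0$ of weight $0$.
Then $v'_0$ is the limit of $v_0$ under a cocharacter whose parabolic subgroup in $G_\tau\times M_\tau$ is $Q_h$.
The vector $f_2(v_0')$ is the component of $f_2(v_0)$ of weight $0$, and it is non-zero by assumption.
So $v_0'$ lies in the same component of $O^{S_\tau}$ as $v_0$, hence in the same $G_\tau\times M_\tau$-orbit.
A limit which stays in the orbit is conjugate to the original point under the unipotent radical of the parabolic subgroup
\cite[Theorem 3.3]{BMRT}. After changing the splitting, we may thus assume that $h$ fixes $v_0$, that is, it takes values in $P$.

Now $h$ is $U_\tau$-conjugate to its projection to $M$. That projection splits $F_M^{h_\tau}$, so it is conjugate to $h_\tau$ under $Q_\tau\cap M_\tau$.
Hence $F\in U_\tau F^{h_\tau}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}, assuming Theorem \ref{points}]
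Let $\cD_x$ be given by $(r,F)$. The reduction to $P$ is a vector $v\in O(k)$ as in \eqref{redpoints}.
As $G$ is transitive on $O$, we may conjugate $(r,F)$ so that $v=v_0$. Then $r$ takes values in $P$ and lifts $\sigma$.
After a further conjugation by $U$ we have $r|_S=\sigma$. By Lemma \ref{cell}, $(dr(\nu_\tau),F_\tau)$ lies in $\cV_\tau$.
\end{proof}

\subsection{Construction of the arc}

We prove that the condition of Theorem \ref{points} is sufficient. Let $(r,F)$ be as in that theorem.

\emph{Step 1: the Borel subgroups.}
The parabolic subgroup $P'_\tau=(Q_\tau\cap M_\tau)U_\tau$ of $G_\tau$ preserves $\cV_\tau$, and $\nu\in\Lie P'_\tau$ on $\cV_\tau$.
For a Borel subgroup $\mathbf B_\tau\subset P'_\tau$, let $\cV(\mathbf B_\tau)\subset\cV_\tau$ be the locus where $\nu\in\Lie\mathbf B_\tau$.
Then $\cV_\tau=P'_\tau\cdot\cV(\mathbf B_\tau)$. Since $P'_\tau/\mathbf B_\tau$ is complete, $\cZ_\tau=P'_\tau\cdot\overline{\cV(\mathbf B_\tau)}$.
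We can therefore choose $\mathbf B_\tau$ so that $(dr(\nu_\tau),F_\tau)\in\overline{\cV(\mathbf B_\tau)}$.

Note that $U_\tau F^{h_\tau}=\mathbf B_\tau F^{h_\tau}$. The Borel subgroup $(\mathbf B_\tau\cap Q_\tau)R_u(Q_\tau)$ of $Q_\tau$ has the same
intersection with $\mathbf B_\tau$ as $Q_\tau$ does. Let $w_\tau$ be its position relative to $\mathbf B_\tau$.
Put $\mathbf G=\prod_\tau G_\tau$, $\mathbf B=\prod_\tau\mathbf B_\tau$ and $w=(w_\tau)_\tau$. The equivariant projection
\begin{equation}\label{proj}
\mathcal B\to\prod_\tau G_\tau/Q_\tau
\end{equation}
maps $V_w$ onto $\prod_\tau\cV(\mathbf B_\tau)$. Being proper, it maps $\overline{V_w}$ onto the closure.
So $F$ lifts to a flag $B'$ with $((dr(\nu_\tau))_\tau,B')\in\overline{V_w}$.

\emph{Step 2: the remaining data of \S\ref{model}.}
Let $H$ be the identity component of the centralizer of $S'$ in $G$. Since each $S_\tau$ maps into $S'$, the group $H$ embeds diagonally in $\mathbf G$.
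We still write $\mu$ for $d\sigma(\mu)$. Then $\fh_j$ is the $\eps^j$-isotypic part of $\fg$, and $H_0$ centralizes $\sigma(S)$.
By Lemma \ref{irred} we have $\mu\in\fm^S=\fz$, so $\fh\cap\fm=\fh_0\cap\fm=\fz$.
Hence the parabolic subgroup $B_H=P\cap H=Z\,(U\cap H)$ is a Borel subgroup of $H$. It is contained in every $\mathbf B_\tau$.

Fix a non-degenerate $G$-invariant symmetric form on $\fg$, and restrict it to $\fh$ and to the $\Lie G_\tau$.
Then $\pr(\nu)_1=\sum_\tau(\nu_\tau)_\eps$. Let $E=\Hom_{S'}(\overline\Xi,\fg)$.
Applying the form to $(e\otimes e')(\bar q)$ defines an $H$-invariant symplectic form on $E$.
We scale it so that its moment map is $m_E(e)=[e,e](\bar q)$.
Let $E_+$ be the sum of $\Hom_{S'}(\overline\Xi,\fu)$ and of any Lagrangian subspace of $\Hom_{S'}(\overline\Xi,\fm)$.
It is Lagrangian in $E$. It is $B_H$-stable because $B_H$ acts trivially on $\fp/\fu$.

By Proposition \ref{untwist}, the relation \eqref{rel} is now exactly the equation of $\cA$.
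Since $dr(\ff)\subset\fu$ by Lemma \ref{irred}, the homomorphism $dr$ and the flag $B'$ define a point $p\in\cM_w$.

\emph{Step 3: changing the reduction.}
By Theorem \ref{density}, there is a $g\in H_0$ with $gp\in\overline{\cM_w^\circ}$.
Replace $(r,F)$ and $p$ by their conjugates under $g$. This changes neither $\cD_x$ nor $r|_S=\sigma$.
The coordinates of the new point take values in $\fp$, so we still have $r(\Pi)\subset P$.
The image of $r(\Pi)$ in $M$ contains $\sigma(S)$. So Lemma \ref{irred} again gives $dr(\ff)\subset\fu$.

\emph{Step 4: the arc.}
Let $\bar\phi$ be the image of $\phi\in\fb_0$ in $\fz$. For general $\phi$ it acts invertibly on $\fg/\fm$, because $d\xi$ does.
Choose a $k[[s]]$-point of the irreducible variety $\overline{\cM_w^\circ}$, centred at $p$, whose generic point lies in $\cM_w^\circ$ and has this property.

Modulo $s^j$, its coordinates $(\phi,N,e,\nu)$ take values in $\fu+s\,\fp[s]/s^j$.
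This is the Lie algebra of the unipotent radical of $P(k[s]/s^j)$, viewed as a group over $k$.
By Theorem \ref{presentation}, they define a compatible system of homomorphisms $r_s$ from $\Pi$ to $P$, deforming $r$, with $r_s|_S=\sigma$.
By \eqref{proj}, the flag defines filtrations $F_s$ which deform $F$ and are stable under the $\nu_\tau$.
The projection $\bar r_s$ of $r_s$ to $M$ sends $\nu_\tau$ into the Lie algebra of $Q_\tau\cap M_\tau$.
So $(r_s,F_s)$ is a deformation of $\cD_x$, and $(\bar r_s,(F_M^{h_\tau})_\tau)$ is a deformation of $\cE_y$.
By versality they come from an arc at $(x,y)$.

The vector $v_0$ is fixed by $(r_s,\bar r_s)$. At the generic point the flag lies in the Schubert cell of $w$, so $F_{s,\tau}\in U_\tau F^{h_\tau}$.
By Lemma \ref{cell} and \eqref{redpoints}, $v_0$ lifts the generic point of the arc to $\Red$.
Finally, a $\Pi$-invariant vector in $(\fg/\fm)\otimes k((s))$, or in its twist by $\eps$, is killed by $\bar\phi$ and is therefore zero.
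So the lift lies in $\Red^\reg$, and Theorem \ref{strategy} gives $(x,y)\in\Xpar$.

\subsection{The converse}

Let $(x,y)\in\Xpar$, and take an arc as in Theorem \ref{strategy}.
It gives pairs $(r,F)$ for $G$ and $(r_M,F_M)$ for $M$ over $k[[s]]$, and a vector $v$ in the set \eqref{redpoints}.
We may assume that $r|_S$ is constant, that $r_M|_S=\sigma$, and that $F_{M,\tau}$ reduces to $F_M^{h_\tau}$.

The vector $v$ is a $k((s))$-point of a connected component of $O^S$. After conjugating $(r,F)$ by $G(k)$, this component contains $v_0$.
After a further conjugation by $U(k)$ we have $r|_S=\sigma$. The component is then $H_0/(U\cap H_0)$, where $H_0$ is the connected
centralizer of $\sigma$ in $G$. As in Step 2 above, $Z\,(U\cap H_0)$ is a Borel subgroup of $H_0$. The Iwasawa decomposition gives
\[
v=(g,z)\,v_0\qquad\text{with }g\in H_0(k[[s]]),\quad z\in Z(k((s))).
\]
The element $(1,z)$ is central in $G\times M$, so it preserves the set \eqref{redpoints}.
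After conjugating $(r,F)$ by $g^{-1}$, we may therefore assume that $v=v_0$. Then $r$ takes values in $P$.

Fix $\tau$, and choose $g_\tau\in M_\tau(k[[s]])$, congruent to $1$ modulo $s$, with $g_\tau F_{M,\tau}=F_M^{h_\tau}$.
The element $(g_\tau,g_\tau)$ fixes $v_0$. By Lemma \ref{cell}, the generic point of $g_\tau\cdot(dr(\nu_\tau),F_\tau)$ lies in $\cV_\tau$.
Its special point therefore lies in $\cZ_\tau$. So the reduction of $(r,F)$ modulo $s$ satisfies the condition of Theorem \ref{points}.
This completes the proof of that theorem, and with it the proofs of Theorems \ref{A}, \ref{B} and \ref{C}. \qed

\begin{thebibliography}{BMRT13}

\bibitem[BMR05]{BMR} M.~Bate, B.~Martin and G.~R\"ohrle,
\emph{A geometric approach to complete reducibility}, Invent. Math. \textbf{161} (2005).

\bibitem[BMRT13]{BMRT} M.~Bate, B.~Martin, G.~R\"ohrle and R.~Tange,
\emph{Closed orbits and uniform $S$-instability in geometric invariant theory}, Trans. Amer. Math. Soc. \textbf{365} (2013).

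\bibitem[Ber08]{Ber} L.~Berger,
\emph{Construction de $(\varphi,\Gamma)$-modules: repr\'esentations $p$-adiques et $B$-paires}, Algebra Number Theory \textbf{2} (2008).

\bibitem[BR12]{BR} R.~Bezrukavnikov and S.~Riche,
\emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012).

\bibitem[BG02]{BG} A.~Braverman and D.~Gaitsgory,
\emph{Geometric Eisenstein series}, Invent. Math. \textbf{150} (2002).

\bibitem[BD21]{BD} C.~Breuil and Y.~Ding, \emph{Bernstein eigenvarieties}, arXiv:2109.06696.

\bibitem[BHS17]{BHS17} C.~Breuil, E.~Hellmann and B.~Schraen,
\emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. \textbf{367} (2017).

\bibitem[BHS19]{BHS19} C.~Breuil, E.~Hellmann and B.~Schraen,
\emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES \textbf{130} (2019).

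\bibitem[Che11]{Che} G.~Chenevier,
\emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011).

\bibitem[CMQ26]{CMQ} A.~Conti, M.~Moakher and J.~Quast,
\emph{The trianguline variety for reductive groups}, arXiv:2607.02215.

\bibitem[Fon04]{Fon} J.-M.~Fontaine,
\emph{Arithm\'etique des repr\'esentations galoisiennes $p$-adiques}, Ast\'erisque \textbf{295} (2004).

\bibitem[Fru23]{Fru} M.~Fruttidoro, \emph{Non-regular trianguline representations}, arXiv:2310.19499.

\bibitem[Gin01]{Gin} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. \textbf{109} (2001).

\bibitem[HM03]{HM} R.~Hain and M.~Matsumoto,
\emph{Weighted completion of Galois groups and Galois actions on the fundamental group of $\mathbb P^1-\{0,1,\infty\}$},
Compositio Math. \textbf{139} (2003).

\bibitem[Hel12]{Hel} E.~Hellmann, \emph{Families of trianguline representations and finite slope spaces}, arXiv:1202.4408.

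\bibitem[KPX14]{KPX} K.~Kedlaya, J.~Pottharst and L.~Xiao,
\emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem[Kis09]{Kis} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. \textbf{170} (2009).

\bibitem[Lab67]{Lab} J.~Labute, \emph{Classification of Demushkin groups}, Canad. J. Math. \textbf{19} (1967).

\bibitem[Liu08]{Liu} R.~Liu,
\emph{Cohomology and duality for $(\varphi,\Gamma)$-modules over the Robba ring}, Int. Math. Res. Not. (2008).

\bibitem[Lus91]{Lus} G.~Lusztig,
\emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[Nak13]{Nak13} K.~Nakamura,
\emph{Deformations of trianguline $B$-pairs and Zariski density of two dimensional crystalline representations},
J. Math. Sci. Univ. Tokyo \textbf{20} (2013).

\bibitem[Nak14]{Nak14} K.~Nakamura,
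\emph{Iwasawa theory of de Rham $(\varphi,\Gamma)$-modules over the Robba ring}, J. Inst. Math. Jussieu \textbf{13} (2014).

\bibitem[Qia25]{Qian} L.~Qian, \emph{The local companion points conjecture}, arXiv:2510.00281.

\bibitem[Saa72]{Saa} N.~Saavedra Rivano, \emph{Cat\'egories tannakiennes}, Lecture Notes in Math. \textbf{265}, Springer, 1972.

\bibitem[Wu22]{Wu22} Z.~Wu,
\emph{Trianguline variety and eigenvariety at points with non-regular Hodge--Tate weights}, PhD thesis, Universit\'e Paris-Saclay, 2022.

\bibitem[Wu24]{Wu24} Z.~Wu,
\emph{Local models for the trianguline variety and partially classical families}, Ann. Sci. \'Ec. Norm. Sup\'er. (2024), arXiv:2103.03823.

\end{thebibliography}

\end{document}
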